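\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\fin}{end}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cha}{char}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}

\begin{document}

\title[Degree Bounds on Invariants]{Degree Bounds on Invariants and a Sublinear Brian\c{c}on--Skoda Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

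\begin{abstract}
Let a linearly reductive group act on an $n$-dimensional space, with null cone cut out by invariants of degree at most $\sigma$. Derksen showed that the invariants are generated in degree $O(\sigma^2 n)$. We obtain $O(\sigma(\sqrt{n\log\delta}+\log\delta))$, where $\delta\geq2$ bounds the degree of the graph of the action. For a fixed semisimple group this is $O(\sigma\sqrt{n\log n})$. For a finite group $G$ one can take $\delta=|G|$; the result then holds in every non-modular characteristic and extends to all syzygies.

These bounds come from a Brian\c{c}on--Skoda theorem for sums of radical ideals, in which the exponent grows with the square root of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a linearly reductive group over an algebraically closed field $k$ and let $V$ be a representation of dimension $n$. Write $B=k[V]$ and $R=B^G$, and suppose that $R\neq k$. A basic problem of invariant theory is to bound the least number $\beta$ such that $R$ is generated in degrees at most $\beta$. For finite groups we have $\beta\leq|G|$, by Noether \cite{noether}, Fleischmann \cite{fleischmann} and Fogarty \cite{fogarty}. This is of the right order only for groups that are close to cyclic \cite{hmp}.

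The general approach goes back to Hilbert \cite{hilbert} and has two steps. Let $\sigma$ be the least number such that the invariants of positive degree at most $\sigma$ cut out the null cone. Equivalently, $R$ is integral over the subalgebra that they generate. The first step is to bound $\sigma$ by geometry, and the second is to pass from $\sigma$ to $\beta$. Popov \cite{popov} made the second step effective, and Derksen made it polynomial.

\begin{theorem}[Derksen \cite{derksen01}]
\label{t:derksen}
In characteristic 0, $\beta\leq\max\{2,\frac38\sigma^2\dim R\}$.
\end{theorem}

Both arguments bound the generators of $R$ as a module over a system of parameters. They therefore lose a factor of about $\dim R$, even when there are parameters of degree $\sigma$. We show that only about the square root of this factor need be lost.

The \emph{graph} of the action is the closure $X$ of $\{(v,gv)\mid v\in V,\ g\in G\}$ in $V\times V$. It is a cone of dimension at most $2n$. Its degree is at most $|G|$ if $G$ is finite, and it is estimated in general in Lemma~\ref{l:graph}. Set
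\[
\mu(d,\delta):=\sqrt{2d\ln(3\delta)}+2\ln(3\delta).
\]

\begin{theorem}
\label{t:main}
For every representation of a linearly reductive group,
\[
\beta\leq(\sigma+2)\,\mu(\dim X,\ \deg X+2).
\]
In particular, if $\cha k=0$ and $G$ is connected and semisimple, then there is a constant $C_G$ such that $\beta\leq C_G\,\sigma\sqrt{n\ln n}$ for all $V$ with $n\geq2$.
\end{theorem}

For finite groups the method also controls the Hilbert ideal $I=R_+B$, and hence the syzygies. Let $S\twoheadrightarrow R$ be the graded polynomial ring on a minimal set of generators. Write $\fin M$ for the top degree of a graded module $M$, and put $t_i^S(R)=\fin\Tor^S_i(R,k)$. Derksen \cite{derksen04} conjectured that $t_i^S(R)\leq(i+1)|G|$. Chardin and Symonds \cite{cs} disproved this, but proved it with $i-1$ added on the right. In the next result the order of the group appears only through its logarithm.

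\begin{theorem}
\label{t:finite}
Let $G$ be any finite group such that $R\hookrightarrow B$ splits over $R$, for example one of order invertible in $k$. Put $E=(\sigma+1)\,\mu(n,|G|+1)$. Then $\fin B/I\leq E$, $\beta\leq E+1$ and
\[
t_i^S(R)\leq(i+1)(E+2)-2\qquad\text{for all } i\geq1.
\]
If $|G|$ is invertible in $k$ and the irreducible summands of $V$ have dimension at most $w$, then the same holds with $E=4(\sigma+1)^2\,w\ln(3|G|+3)$, whatever the dimension of $V$.
\end{theorem}

The standard bound, from a regular sequence inside $I$, is $\fin B/I\leq n(\sigma-1)$. Theorem~\ref{t:finite} improves on it as soon as $\ln|G|$ is small compared with $n$.

Both theorems come from a result that makes no mention of groups. The Brian\c{c}on--Skoda theorem \cite{bs,ls} gives $\overline{J^N}\subseteq J$ for every ideal $J$ of a polynomial ring in $N$ variables, where the bar denotes integral closure. For a sum of a few radical ideals of moderate degree, a much smaller exponent suffices.

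\begin{theorem}
\label{t:bs}
Let $J_1,\ldots,J_r$ be homogeneous radical ideals in a polynomial ring over $k$, and let $J$ be their sum. Suppose that their minimal primes all have dimension at most $d$, and that the degrees of these primes add up to at most $\delta$. Then
\[
\overline{J^{\ell}}\subseteq J\qquad\text{for every integer }\ell>r\,\mu(d,\delta).
\]
\end{theorem}

In Section~\ref{s:diag} we give examples in which these bounds are of the right order. In all of them the logarithm of the degree is at least comparable to the dimension. We do not know whether the square root term is ever needed, and we have not been able to remove it. Thus we fall short of the bound $\beta=O(\sigma\log|G|)$ for finite groups, which is suggested by the theorem of van Emde Boas and Kruyswijk \cite{ebk} for abelian groups.

In Section~\ref{s:gb} we prove a weighted form of Theorem~\ref{t:bs}, and in Section~\ref{s:graph} we apply it to invariants. The proof constructs, in effect, a Frobenius splitting that vanishes to nearly maximal order along many subvarieties at once. It combines several known ideas.

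The ideal of the graph was brought into invariant theory by Derksen \cite{derksen99}, and Derksen and Sidman \cite{ds} used it to reprove Noether's bound. The use of Frobenius powers follows Hochster and Huneke \cite{hh1,hh2}, and the pigeonhole step is the one behind the summation formulas for multiplier and test ideals \cite{mustata,takagi}. Splittings compatible with a diagonal are a standard route to projective normality \cite{rr}, splittings of maximal multiplicity appear in \cite{lmp}, and Knutson \cite{knutson} recognizes splittings by their initial terms. Our auxiliary form is found by a dimension count and a tail estimate, as in Diophantine approximation \cite{roth,fw}, and is close in spirit to the basis type divisors of \cite{fo}. For recent Brian\c{c}on--Skoda theorems, with the exponent given by the number of generators, see \cite{mmrs}.

\section{Preliminaries}
\label{s:prelim}

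Throughout, $k$ is algebraically closed. For finite groups this loses nothing, since extending the field does not change the numbers in Theorem~\ref{t:finite}. Polynomial rings other than $S$ are standard graded, ideals are homogeneous, and splittings preserve degree.

Let $P=k[z_1,\ldots,z_N]$, with homogeneous maximal ideal $\m$. The dimension and degree of a prime $\p$ are the Krull dimension and multiplicity of $P/\p$. The degree of a reducible variety is the sum of the degrees of its components. We write $\ord_\p f$ for the largest $s$ such that $f\in\p^sP_\p$.

A \emph{valuation} will mean a discrete valuation $\nu$ of the fraction field of $P$ that is non-negative on $P$. For an ideal $\fa$, let $\nu(\fa)$ be the least value of $\nu$ on $\fa$. An element $b$ lies in $\overline{\fa}$ if and only if $\nu(b)\geq\nu(\fa)$ for all $\nu$ \cite[Theorem 6.8.3]{hs}. In that case an equation of integral dependence gives a $t_0$ such that
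\begin{equation}
\label{e:int}
b^{t+t_0}\in\fa^t\qquad\text{for all }t\geq0.
\end{equation}

Suppose that $\cha k=p>0$ and that $q$ is a power of $p$. The ideal generated by the $q$th powers of the elements of $J$ is denoted by $J^{[q]}$. Since Frobenius is flat on $P$, we have
\begin{equation}
\label{e:colon}
J^{[q]}:b^q=(J:b)^{[q]},
\end{equation}
and $J^{[q]}$ has the same associated primes as $J$. If $\p$ has height $c$, then $\p P_\p$ has $c$ generators, so $\p^{cq}P_\p\subseteq\p^{[q]}P_\p$. For a radical ideal $J$ it follows that
\begin{equation}
\label{e:symb}
\ord_\p f\geq q\hgt\p\ \text{ for all minimal primes $\p$ of $J$}\quad\Longrightarrow\quad f\in J^{[q]}.
\end{equation}

We will need two inequalities. The first is Gr\"unbaum's \cite{grunbaum}: a closed half-space that contains the centroid of a convex body contains at least $1/e$ of its volume. The second is Chernoff's: a binomial random variable with mean $\lambda$ is at most $\lambda-t$ with probability at most $\exp(-t^2/2\lambda)$, for $t\geq0$.

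The degree of the graph enters our bounds only through its logarithm, so a crude estimate is enough.

\begin{lemma}
\label{l:graph}
Suppose that $G$ is embedded in an affine space as a closed subvariety of degree $\Delta$, and that its matrix entries on $V$ are polynomials of degree at most $A$, where $A\geq1$. Let $s$ be the largest dimension of an orbit. Then every component of $X$ has dimension $n+s$, and $\deg X\leq\Delta(An)^s$.
\end{lemma}

\begin{proof}
Let $G_0$ be a component of $G$, and let $X_0$ be the closure of the image of the map $\phi\colon V\times G_0\to V\times V$ given by $\phi(v,g)=(v,gv)$. Projecting to the first factor shows that $\dim X_0=n+s$. Hence a general fibre of $\phi$ has the form $\{v\}\times F$, where $F$ has pure dimension $\dim G-s$.

Choose $g\in F$ and an affine subspace $\Lambda$ of codimension $\dim G-s$ such that $g$ is an isolated point of $F\cap\Lambda$. Let $Z$ be a component of $G_0\cap\Lambda$ through $g$. Then $\dim Z\geq s$, and $\deg Z\leq\deg G_0$ by B\'ezout's inequality. The restriction of $\phi$ to $V\times Z$ has an isolated point in one of its fibres, so it is generically finite. Therefore $\dim Z=s$ and $V\times Z$ dominates $X_0$.

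Pulling back by $\phi$ embeds $k[X_0]_m$ in $B_m\otimes k[Z]_{\leq Am}$. Comparing dimensions as $m\to\infty$, we obtain
\[
\deg X_0\leq\binom{n+s-1}{s}A^s\deg Z\leq(An)^s\deg G_0 .
\]
Now add over the components of $G$.
\end{proof}

\section{Diagonal Groups}
\label{s:diag}

Let $m\geq2$ be invertible in $k$, and let $G$ be the group of $l$-tuples $(\zeta_1,\ldots,\zeta_l)$ of $m$th roots of unity. Let it act on $B=k[x_0,\ldots,x_l]$ by multiplying $x_i$ by $\zeta_i$ for $i\geq1$, and $x_0$ by $\zeta_1\cdots\zeta_l$. The powers $x_i^m$ are invariant, so $\sigma\leq m$.

The monomial $x_0(x_1\cdots x_l)^{m-1}$ is invariant, and none of its proper divisors of positive degree is. Thus $\beta\geq l(m-1)+1$ and $\fin B/I\geq l(m-1)$. Here $n=l+1$ and $\ln|G|=l\ln m$, so Theorems~\ref{t:main} and~\ref{t:finite} give upper bounds of order $lm\ln m$. For fixed $m$ they are therefore sharp up to a constant as $l\to\infty$.

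A similar example tests Theorem~\ref{t:bs}. Suppose that $\cha k\neq2$ and, in $k[x_1,\ldots,x_d,y_1,\ldots,y_d]$, take
\[
J_1=(x_1^2-y_1^2,\ldots,x_d^2-y_d^2),\qquad J_2=(y_1,\ldots,y_d).
\]
These ideals are radical of dimension $d$, and $\delta=2^d+1$, so $\mu(d,\delta)=O(d)$. Their sum $J$ is generated by the $x_i^2$ and the $y_i$. Each $x_ix_j$ is integral over $J$, so $x_1\cdots x_d$ is integral over $J^{\lfloor d/2\rfloor}$. It does not lie in $J$. Hence no exponent of smaller order than $\ln\delta$ is possible.

\section{General Bounds for Sums of Ideals}
\label{s:gb}

We begin by counting the conditions for a form to vanish to a given order along a prime. A prime of degree $\delta$ imposes, asymptotically, at most $\delta$ times as many conditions as a linear one.

\begin{lemma}
\label{l:count}
Let $\p\subset P$ be a prime of dimension $d\geq1$ and height $c=N-d$. Let $0<\mu<c$ and put $\theta=(c-\mu)/N$. Set
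\[
U_m(\p)=\{f\in P_m\mid\ord_\p f\geq\theta m\}.
\]
Then
\[
\limsup_{m\to\infty}\frac{\dim P_m/U_m(\p)}{\dim P_m}\leq(\deg\p)\exp\Big(-\frac{\mu^2}{2(d+\mu)}\Big).
\]
\end{lemma}

\begin{proof}
Choose a smooth closed point of the zero set of $\p$. Then choose linear coordinates $u=(u_1,\ldots,u_c)$ and $v=(v_1,\ldots,v_d)$ on $k^N$ such that $v$ restricts to coordinates on the tangent space there. In the completed local ring at this point, $\p$ is generated by elements $u_i-\varphi_i(v)$, where the $\varphi_i$ are power series. Taylor's formula reads
\[
f=\sum_{\alpha\in\mathbb N^c}(\partial^\alpha f)(\varphi(v),v)\,(u-\varphi(v))^\alpha,
\]
where $\partial^\alpha$ is the Hasse derivative with respect to $u$. If $\partial^\alpha f\in\p$ whenever $|\alpha|<\theta m$, then $f$ lies in the extension of $\p^{\lceil\theta m\rceil}$ to the completion, and so $\ord_\p f\geq\theta m$ by faithful flatness. Consequently
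\[
\dim P_m/U_m(\p)\leq\sum_{0\leq j<\theta m}\binom{j+c-1}{c-1}\dim(P/\p)_{m-j}.
\]
Since $\theta<1$, we have $\dim(P/\p)_{m-j}=(\deg\p+o(1))\binom{m-j+d-1}{d-1}$ uniformly over this range of $j$. The sum is thus $\deg\p+o(1)$ times the number of monomials of degree $m$ that have degree less than $\theta m$ in $u$.

The proportion of such monomials tends to the probability that a uniform random point of the simplex
\[
\Sigma=\{a\in\mathbb R_{\geq0}^N\mid a_1+\cdots+a_N=1\}
\]
has $d$ specified coordinates with sum at least $1-\theta=(d+\mu)/N$. This sum is distributed as the $d$th smallest of $N-1$ independent uniform points of $[0,1]$. So we want the probability that at most $d-1$ of these points fall below $(d+\mu)/N$. If that happens and we add one more independent point, then at most $d$ of the $N$ points fall below $(d+\mu)/N$. The number that do so is binomial with mean $d+\mu$, and Chernoff's inequality gives the result.
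\end{proof}

Fix a monomial order on $P$. A form with initial monomial $(z_1\cdots z_N)^M$ is only mildly singular, in the sense that its powers stay outside $\m^{[q]}$ for as long as their degree permits. We now find one that still vanishes to high order along given primes.

\begin{proposition}
\label{p:form}
Let $\mathcal P$ be a finite set of primes of $P$ of dimension at most $d$, whose degrees add up to at most $\delta$. Put $\mu=\mu(d,\delta)$. Then there are an integer $M\geq1$ and a form $f$ with initial monomial $(z_1\cdots z_N)^M$ such that
\[
\ord_\p f\geq(\hgt\p-\mu)M\qquad\text{for all }\p\in\mathcal P.
\]
\end{proposition}

\begin{proof}
The inequality is automatic if $\hgt\p\leq\mu$ or $\p=\m$, so we discard such primes. If none remain, take $f=z_1\cdots z_N$. Otherwise $N\geq2$, and we let $U_m$ be the intersection of the spaces $U_m(\p)$ of Lemma~\ref{l:count}.

Write $L=\ln(3\delta)$. Then $\mu(\mu-2L)=\mu\sqrt{2dL}\geq2dL$, that is, $\mu^2/(2(d+\mu))\geq L$. By Lemma~\ref{l:count},
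\begin{equation}
\label{e:third}
\limsup_{m\to\infty}\frac{\dim P_m/U_m}{\dim P_m}\leq\delta e^{-L}=\frac13<\frac1e .
\end{equation}

Identify the monomials of degree $m$ with the points of $\Sigma_m=\Sigma\cap\frac1m\mathbb Z^N$. Let $T_m\subseteq\Sigma_m$ be the set of initial monomials of the nonzero elements of $U_m$; it has $\dim U_m$ elements. We claim that, for large $m$, the convex hull of $T_m$ contains the centroid $o=(1/N,\ldots,1/N)$ of $\Sigma$.

If it does not, then some closed half-space of the affine span of $\Sigma$ contains $o$ and misses $T_m$. By Gr\"unbaum's inequality it contains at least $1/e$ of the volume of $\Sigma$. The proportion of $\Sigma_m$ in a half-space differs from the corresponding proportion of the volume by $O(1/m)$, uniformly in the half-space. This is because only $O(m^{N-2})$ lattice cells meet the boundary of $\Sigma$ or a given hyperplane section of it. So the complement of $T_m$ makes up at least $1/e-O(1/m)$ of $\Sigma_m$. For large $m$ this contradicts \eqref{e:third}, which proves the claim.

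Fix such an $m$. Since all the points involved are rational, $o$ is the average of some $a_1,\ldots,a_l\in T_m$, with repetitions allowed. Choose $f_j\in U_m$ with initial monomial $a_j$ and set $f=f_1\cdots f_l$. The initial monomial of $f$ is $(z_1\cdots z_N)^M$ with $M=lm/N$. Moreover $\ord_\p f\geq lm(\hgt\p-\mu)/N=(\hgt\p-\mu)M$.
\end{proof}

\begin{theorem}
\label{t:weighted}
Let $J_1,\ldots,J_r$ be radical ideals of $P$, with $J$, $d$ and $\delta$ as in Theorem~\ref{t:bs}. Let $e_1,\ldots,e_r$ be positive rational numbers such that
\[
\mu(d,\delta)\Big(\frac1{e_1}+\cdots+\frac1{e_r}\Big)<1 .
\]
If a form $b$ satisfies $\nu(b)\geq\min_i e_i\,\nu(J_i)$ for every valuation $\nu$, then $b\in J$.
\end{theorem}

\begin{proof}
We may suppose that the $J_i$ are nonzero and proper. Write $\mu=\mu(d,\delta)$. Choose an integer $a\geq1$ such that every $ae_i$ is an integer, and put $\fa=\sum_iJ_i^{ae_i}$. The hypothesis says that $b^a\in\overline\fa$.

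First suppose that $\cha k=p>0$. Apply Proposition~\ref{p:form} to the set of all minimal primes of the $J_i$, obtaining $f$ and $M$. For a large power $q$ of $p$, set $h=f^{\lfloor(q-1)/M\rfloor}$. The initial monomial of $h$ is $(z_1\cdots z_N)^j$, where $q-M\leq j\leq q-1$. Since $\m^{[q]}$ is a monomial ideal, it follows that
\begin{equation}
\label{e:pure}
h\notin\m^{[q]} .
\end{equation}
At each of our primes we also have $\ord_\p h\geq(\hgt\p-\mu)q-NM$. By \eqref{e:symb},
\begin{equation}
\label{e:push}
hJ_i^{\,u}\subseteq J_i^{[q]}\qquad\text{whenever }u\geq\mu q+NM .
\end{equation}

By \eqref{e:int}, $b^q\in\fa^t$ with $t=\lfloor q/a\rfloor-t_0$, where $t_0$ does not depend on $q$. The ideal $\fa^t$ is the sum of the products $\prod_iJ_i^{ae_it_i}$ with $t_1+\cdots+t_r=t$. If such a product had $ae_it_i<\mu q+NM$ for every $i$, we would get
\[
\lfloor q/a\rfloor-t_0<\frac{\mu q+NM}{a}\sum_i\frac1{e_i},
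\]
which is false for large $q$. So \eqref{e:push} applies to some factor of each product, and $hb^q\in J^{[q]}$. By \eqref{e:colon}, $h\in(J:b)^{[q]}$. In view of \eqref{e:pure}, the homogeneous ideal $J:b$ is not contained in $\m$. Hence $b\in J$.

Now suppose that $\cha k=0$ and that $b\notin J$. Choose a finitely generated subring $C\subset k$ over which we can define $b$, the $J_i$, their minimal primes, and an equation of integral dependence of $b^a$ on $\fa$. We use generic freeness and the constructibility of the set of geometrically integral fibres. After inverting a nonzero element of $C$, they give the following for every homomorphism from $C$ to an algebraically closed field.
\begin{enumerate}[(a)]
\item Each of the primes specializes to a prime with the same Hilbert function.
\item Each $J_i$ specializes to the intersection of the specializations of its minimal primes.
\item The specialization of $b$ is not in the specialization of $J$.
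\end{enumerate}
The equation of integral dependence specializes as well. Taking the algebraic closure of the residue field at a maximal ideal of $C$, we obtain a counterexample in positive characteristic, and we have seen that there is none.
\end{proof}

The ideal $\overline{J^\ell}$ is homogeneous, and its elements satisfy $\nu(b)\geq\ell\min_i\nu(J_i)$. So Theorem~\ref{t:bs} is the case $e_1=\cdots=e_r=\ell$.

\section{The Graph of the Action}
\label{s:graph}

We now take $P=B\otimes B=k[V\times V]$, and write $b(x)=b\otimes1$ and $b(y)=1\otimes b$ for $b\in B$. Let $J_X$ be the ideal of the graph, and put $\fx=B_+\otimes B$ and $\fy=B\otimes B_+$. These last two are primes of dimension $n$ and degree 1, and $\fx\fy=\fx\cap\fy$ is radical.

Let $f_1,\ldots,f_l$ be nonzero homogeneous invariants, of degrees $1\leq d_j\leq\sigma$, such that $R$ is integral over $k[f_1,\ldots,f_l]$. The number $\sigma$ enters the proof through the following lemma.

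\begin{lemma}
\label{l:val}
Let $b\in B$ be a form of degree $D\geq1$ that is integral over $k[f_1,\ldots,f_l]$. Then every valuation $\nu$ satisfies
\begin{align}
\nu(b(x))&\geq\min\Big\{\frac D\sigma\,\nu(J_X),\ \frac D2\,\nu(\fx\fy)\Big\},\label{e:v1}\\
\nu(b(x))&\geq\min\Big\{\frac D\sigma\,\nu(J_X),\ D\,\nu(\fy)\Big\}.\label{e:v2}
\end{align}
\end{lemma}

\begin{proof}
Let $\rho$ be the least of the numbers $\nu(f_j(x))/d_j$, and fix a $j$ that attains it. There is an equation $b^m+a_1b^{m-1}+\cdots+a_m=0$ in which $a_i\in k[f_1,\ldots,f_l]$ is homogeneous of degree $iD$. We have $\nu(a_i(x))\geq iD\rho$, and therefore $\nu(b(x))\geq D\rho$.

The element $f_j(x)-f_j(y)$ lies in $J_X$. If its value is at most $d_j\rho$, then $\nu(J_X)\leq\sigma\rho$ and both inequalities hold. Otherwise $\nu(f_j(y))=\nu(f_j(x))=d_j\rho$. Since $f_j(x)\in\fx^{d_j}$ and $f_j(y)\in\fy^{d_j}$, this gives $\nu(\fx)\leq\rho$ and $\nu(\fy)\leq\rho$. Again both inequalities hold.
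\end{proof}

\begin{proposition}
\label{p:red}
Suppose that $G$ is linearly reductive and that
\[
D>(\sigma+2)\,\mu(\dim X,\deg X+2).
\]
Then $R_D\subseteq R_+^2$.
\end{proposition}

\begin{proof}
Let $b\in R_D$. The minimal primes of $J_1=J_X$ and $J_2=\fx\fy$ have dimension at most $\dim X$, and their degrees add up to $\deg X+2$. By \eqref{e:v1}, Theorem~\ref{t:weighted} applies with $e_1=D/\sigma$ and $e_2=D/2$. Thus
\[
b(x)=F+F'\qquad\text{with }F\in J_X\text{ and }F'\in B_+\otimes B_+ .
\]
Both ideals are stable under $G\times G$, and $b(x)$ is invariant. After applying the Reynolds operator of $G\times G$, we may therefore assume that $F'\in R_+\otimes R_+$. Now restrict to the diagonal of $V\times V$. It lies in $X$, so $F$ restricts to 0, while $F'$ restricts to an element of $R_+^2$.
\end{proof}

This proves the first part of Theorem~\ref{t:main}.

For the second part we may assume that $G$ is simply connected. Embed it in $\End W$, where $W$ is the sum of the fundamental representations, and let $\Delta$ be its degree there. The irreducible representation with highest weight $\sum a_i\omega_i$ occurs in the $(\sum a_i)$th tensor power of $W$, and its dimension exceeds every $a_i$. So the matrix entries on $V$ have degree at most $n\operatorname{rank}G$. Lemma~\ref{l:graph} now shows that $\ln(\deg X+2)$ is at most $\ln n$ times a constant depending only on $G$. Since $\dim X\leq2n$, the second part follows.

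\begin{proposition}
\label{p:fin}
Suppose that $G$ is finite and that $R\hookrightarrow B$ splits over $R$. Then
\[
\fin B/I\leq(\sigma+1)\,\mu(n,|G|+1).
\]
\end{proposition}

\begin{proof}
We may assume that $G$ acts faithfully. The graph is a union of $|G|$ linear subspaces of dimension $n$, and all of $B$ is integral over $k[f_1,\ldots,f_l]$. Let $b\in B_D$, where $D$ exceeds the stated bound. By \eqref{e:v2}, Theorem~\ref{t:weighted} applies to $J_1=J_X$ and $J_2=\fy$, with $e_1=D/\sigma$ and $e_2=D$. Thus $b(x)\in J_X+\fy$.

Let $\pi\colon B\to R$ be a splitting, and define $\psi\colon B\otimes B\to B$ by $\psi(a\otimes a')=a\,\pi(a')$. Then $\psi(b(x))=b$ and $\psi(\fy)\subseteq I$, so it is enough to check that $\psi(J_X)=0$.

Let $K$ be the fraction field of $B$. The map $\pi$ extends to a $K^G$-linear endomorphism of $K$. By Galois theory, this has the form $\sum_gc_g\,g$ with $c_g\in K$. Hence $\psi$ is a $K$-linear combination of the maps $a\otimes a'\mapsto a\,g(a')$. Each of these is restriction to a component of $X$, and so vanishes on $J_X$.
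\end{proof}

Because this bound is sublinear in $n$, it can be applied to the part of $V$ that a single monomial involves.

\begin{corollary}
\label{c:free}
Suppose that $|G|$ is invertible in $k$ and that the irreducible summands of $V$ have dimension at most $w$. Then
\[
\fin B/I\leq4(\sigma+1)^2\,w\ln(3|G|+3).
\]
\end{corollary}

\begin{proof}
Choose coordinates adapted to a decomposition of $V$ into irreducibles, and take a monomial of degree $D\geq1$ that is not in $I$. It belongs to $k[V']\subseteq B$, where $V'$ is the sum of at most $D$ of the summands, and it is not in the Hilbert ideal of $V'$. Restriction maps $R$ onto $k[V']^G$, so the null cone of $V'$ is also cut out in degrees at most $\sigma$.

Put $L=\ln(3|G|+3)$ and $T=(\sigma+1)^2wL$. Proposition~\ref{p:fin}, applied to $V'$, gives
\[
D\leq(\sigma+1)\big(\sqrt{2DwL}+2L\big)\leq\sqrt{2DT}+T .
\]
Hence $D\leq(2+\sqrt3)\,T\leq4T$.
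\end{proof}

Whenever $G$ is finite and $R\hookrightarrow B$ splits, Chardin and Symonds \cite[Lemma 2.1 and Theorem 1.2]{cs} show that
\[
\beta\leq\fin B/I+1\qquad\text{and}\qquad t_i^S(R)\leq(i+1)(\fin B/I+2)-2 .
\]
Together with Proposition~\ref{p:fin} and Corollary~\ref{c:free}, this proves Theorem~\ref{t:finite}.

Any bound on $\sigma$ can now be substituted. For a group permuting $n$ variables, the elementary symmetric functions give $\sigma\leq n$, and the classical bound is G\"obel's $\beta\leq\max\{n,\binom n2\}$ \cite{goebel}.

\begin{corollary}
Let $G$ be a group of permutations of $n\geq2$ variables, of order invertible in $k$. Then
\[
\beta\leq(n+1)\,\mu(n,|G|+1)+1,
\]
which is $o(n^2)$ if $\ln|G|=o(n)$. If $G$ is primitive and does not contain the alternating group, then $\beta$ and all the ratios $t_i^S(R)/(i+1)$ are $O(n^{7/4}\sqrt{\ln n})$, with an absolute constant.
\end{corollary}

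\begin{proof}
Apply Theorem~\ref{t:finite}. For the last statement, use Mar\'oti's bound $|G|<50\,n^{\sqrt n}$ for such groups \cite{maroti}.
\end{proof}

\begin{remark}
For an example with a connected group, let $\cha k=0$ and let $\SL_m\times\SL_m$ act on tuples of $m\times m$ matrices by $Y\mapsto gYh^{T}$, where $m\geq2$. Derksen and Makam \cite{dm} prove that $\sigma\leq m^2-m$. They reduce to tuples of length $m^2$ by Weyl's theorem, and deduce that $\beta\leq m^6$. With $n=m^4$, $\Delta=m^2$ and $A=2$, Lemma~\ref{l:graph} gives $\ln\deg X=O(m^2\ln m)$. The same value of $\sigma$ in Theorem~\ref{t:main} then yields $\beta=O(m^5\sqrt{\ln m})$.
\end{remark}

\end{document}
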